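\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\bv}{{\bf v}}\newcommand{\bu}{{\bf u}}\newcommand{\bw}{{\bf w}}\newcommand{\be}{{\bf e}}
\newcommand{\sHom}{\mathcal{H}om}\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
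\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Saturation for semistable sheaves on log del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a projective orbifold surface, and let $H$ be an ample divisor with $K_\cX\cdot H<0$. Examples include weighted projective planes and all log del Pezzo surfaces, with any polarization. In this paper, we prove that the existence problem for sheaves on $\cX$ is saturated: if a multiple of a class $\bv$ contains a (semi)stable sheaf, then so does $\bv$. It follows that a single sharp Bogomolov inequality, independent of the rank, governs the existence of slope semistable sheaves.

We then show that the moduli spaces are irreducible and characterize the generic Harder--Narasimhan filtration. The proofs need neither a ruling nor an exceptional collection. They rest on a congruence modulo $p$ for a Chern number of twisted bundles. As an application, we describe the Hilbert functions of weighted homogeneous ideals of finite colength in two variables by a system of linear inequalities.
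\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cX$ be a complex projective orbifold surface with a polarization $H$, and let $\Lambda$ be its numerical Grothendieck group. Sheaves on such surfaces include reflexive sheaves on surfaces with quotient singularities, parabolic bundles, and sheaves equivariant under a finite group. The first question about the moduli space $M_H(\bv)$ of semistable sheaves of class $\bv\in\Lambda$ is whether it has any points.

Direct sums show that $M_H(n\bv)$ is nonempty if $M_H(\bv)$ is. The \emph{saturation problem} asks for the converse. It is a basic issue, because the usual necessary conditions for semistability, such as Bogomolov's inequality, involve only $\bv/r(\bv)$. Conditions of this kind can be sufficient only if saturation holds.

On $\PP^2$, saturation can be read off from the classification of Dr\'ezet and Le Potier \cite{DLP}. Coskun and Huizenga prove it for Hirzebruch surfaces \cite[Proposition 9.8]{CH}, and Levine and Zhang study the existence problem on anticanonically polarized del Pezzo surfaces \cite{LZ}. These last two papers construct prioritary sheaves explicitly, and they use Walter's irreducibility theorem \cite{Walter}, which applies when there is a ruling whose fiber class $F$ satisfies $(K+F)\cdot H<0$. Much less is known on orbifolds. The moduli spaces were constructed by Nironi \cite{Nironi}. In ranks one and two they have been studied by torus localization on weighted projective planes \cite{GJK} and on Hirzebruch orbifolds \cite{Wang}. The local rank one theory for abelian groups is developed in \cite{Evain,MS,BG}, and Bogomolov-type necessary conditions on singular schemes are obtained in \cite{LM}.

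In this paper, we solve the saturation problem in every rank under the single hypothesis
$$K_\cX\cdot H<0,$$
which is in force throughout.

\begin{example}
The hypothesis holds in the following cases.
\begin{enumerate}
\item $\cX$ is the canonical orbifold of a log del Pezzo surface, such as $\PP(a,b,c)$, and $H$ is arbitrary.
\item $\cX=[S/G]$ for a finite group $G$ of automorphisms of a del Pezzo surface $S$, and $H$ is arbitrary.
\item $\cX$ is a root stack of any order along a smooth curve $D$ on a smooth surface $S$ with $(K_S+D)\cdot H\leq 0$. Bundles on $\cX$ are then parabolic bundles on $(S,D)$ \cite{Borne}. For instance, $D$ can be a plane cubic.
\item $\cX$ is a blowup of $\PP^2$ at any number of points, and $H$ is close to the class of a line.
\end{enumerate}
\end{example}

\subsection{Saturation} Our main result is the following.

\begin{theorem}[See Theorem \ref{thm-sat} and Propositions \ref{prop-stable} and \ref{prop-lf}]\label{thm-main}
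Let $\bv\in\Lambda$ have positive rank, and let $n\geq1$. If there is a semistable sheaf of class $n\bv$, then there is a semistable sheaf of class $\bv$. The same holds for $\mu$-semistable, stable and $\mu$-stable sheaves.

If $\cX$ has only finitely many stacky points and $r(\bv)\geq2$, then all four statements also hold for vector bundles.
\end{theorem}

As far as we know, the theorem is new in this generality even when $\cX$ is an ordinary smooth surface.

\subsection{Sharp Bogomolov inequalities}
Let $[\OO_x]$ be the class of a general point. Define the \emph{total slope} $\xi(\bv)$ to be the image of $\bv/r(\bv)$ in $\Lambda_\QQ/\QQ[\OO_x]$. On an ordinary surface it amounts to $c_1/r$; on an orbifold it also records the isotropy data. The discriminant is $\Delta=c_1^2/2r^2-\ch_2/r$.

\begin{theorem}[See Corollary \ref{cor-delta}]
There is a function $\delta_H(\xi)$ with values in $[0,\infty]$ such that, for every $\bv\in\Lambda$ of positive rank,
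\begin{enumerate}
\item $\mu$-semistable sheaves of class $\bv$ exist if $\Delta(\bv)>\delta_H(\xi(\bv))$, and
\item they do not exist if $\Delta(\bv)<\delta_H(\xi(\bv))$.
\end{enumerate}
For a given $\xi$, either all or none of the classes with $\Delta=\delta_H(\xi)$ contain $\mu$-semistable sheaves.
\end{theorem}

\subsection{The generic Harder--Narasimhan filtration}
Call an interval $J\subset\RR$ a \emph{window} if any two of its points differ by less than $-K_\cX\cdot H$. Let $\cP_J(\bv)$ be the stack of torsion-free sheaves of class $\bv$ all of whose Harder--Narasimhan slopes lie in $J$. These stacks replace the stacks of prioritary sheaves.

\begin{theorem}[See Theorems \ref{thm-sat} and \ref{thm-irr} and Corollary \ref{cor-HN}]\label{thm-window}
Let $J$ be a window, and let $\bv\in\Lambda$ have positive rank.
\begin{enumerate}
\item $\cP_J(\bv)$ is nonempty if and only if $\bv$ is a positive rational combination of classes of semistable sheaves with slopes in $J$.
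\item In that case $\cP_J(\bv)$ is smooth and irreducible. In particular, $M_H(\bv)$ is irreducible whenever it is nonempty.
\item In that case there is a unique decomposition $\bv=\bv_1+\cdots+\bv_\ell$ into classes of semistable sheaves with slopes in $J$, with strictly decreasing reduced Hilbert polynomials, and with $\chi(\bv_i,\bv_j)=0$ for $i<j$. The space $M_H(\bv)$ is nonempty if and only if $\ell=1$.
\end{enumerate}
\end{theorem}

For Hirzebruch surfaces, the criterion in (3) is due to Coskun and Huizenga \cite[Theorem 5.3]{CH}. It reduces existence to lower rank for all classes in the cones of (1). We do not give a formula for $\delta_H$.

\subsection{Hilbert functions}
Saturation has content even in rank one. For a weighted grading of $\CC[x,y]$, lex-segment ideals need not exist (see \cite{MS}), so Macaulay's description of Hilbert functions does not carry over. The next result gives a substitute.

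\begin{corollary}[See \S\ref{ssec-hilb}]\label{cor-hilb}
Give $x$ and $y$ positive degrees $a$ and $b$. A finitely supported function $h:\ZZ_{\geq0}\to\ZZ_{\geq0}$ is the Hilbert function of a graded quotient of $\CC[x,y]$ if and only if there is a real-valued function $f:\ZZ_{\geq0}^2\to[0,1]$, nonincreasing in each variable, such that
$$\sum_{ai+bj=d}f(i,j)=h(d)\quad\text{for all }d.$$
\end{corollary}

\subsection{The method}
After a generic refinement of stability, the smallest semistable class on a ray has a projective moduli space $M$ consisting of stable sheaves. The class of a point $V\in M$ is a Chern class of the complex $\mathrm R\Hom(-,V)$. This observation goes back to Mukai \cite{Mukai}, Ellingsrud and Str\o mme \cite{ES} and Beauville \cite{Beauville}; we use it for irreducibility in the manner of Kaledin, Lehn and Sorger \cite{KLS}. The new step is to show that the resulting Chern number, which equals $1$, is divisible by every prime that divides the class of $V$. Since $M$ is not known in advance to carry a universal family, this must be proved for twisted bundles, whose Chern classes need not be integral.

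\subsection*{Organization of the paper}
In \S\ref{sec-prelim}, we set up the moduli spaces. In \S\ref{sec-cong}, we prove the congruence, and in \S\ref{sec-sat} we deduce saturation for semistable sheaves. In \S\ref{sec-irr}, we prove irreducibility. In \S\ref{sec-app}, we treat stable sheaves and vector bundles and give the applications.

\section{Preliminaries}\label{sec-prelim}

In this section, we fix notation and collect the facts about moduli of sheaves that we need.

\subsection{Orbifold surfaces}
An \emph{orbifold surface} is a smooth, connected, proper Deligne--Mumford stack $\cX$ of dimension two over $\CC$, with trivial generic stabilizer and projective coarse space. The divisor $H$ is pulled back from the coarse space. We refer to \cite{Nironi,BS} for sheaves on $\cX$, including Serre duality and the openness of stability conditions.

Write $\chi(F,G)=\sum(-1)^i\dim\Ext^i(F,G)$. The left and right radicals of this form on $K(\cX)$ agree by Serre duality, and $\Lambda$ is the quotient by the radical. By Riemann--Roch \cite{Toen}, $\Lambda$ is free of finite rank, and the rank $r$, the slope $\mu=c_1\cdot H/r$ and the discriminant depend only on the class in $\Lambda$. At a point $x$ with stabilizer $G_x$, the virtual representation
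$$[F]|_x=\sum(-1)^i\Tor_i(F,\CC_x)$$
also depends only on this class, as one sees by pairing with skyscraper sheaves.

\subsection{Stability}
Fix a vector bundle $\cE$ whose fiber at each point is a positive multiple of the regular representation of the stabilizer. The pushforward of the structure sheaf from a finite flat cover by a smooth projective surface \cite{KV} is an example. The \emph{reduced Hilbert polynomial} of a torsion-free sheaf is
$$p_F(k)=\chi(\cE,F(kH))/r(F).$$
By Riemann--Roch, the ordering by $p_F$ refines the ordering by slope. (Semi)stability is defined using $p_F$, and $\mu$-(semi)stability using $\mu$, as in \cite{HL}.

\begin{lemma}\label{lem-ext2}
If $F$ and $G$ are torsion-free with all Harder--Narasimhan slopes in a window $J$, then $\Ext^2(F,G)=0$. Hence $\cP_J(\bv)$ is smooth of pure dimension $-\chi(\bv,\bv)$.
\end{lemma}
\begin{proof}
The dual of $\Ext^2(F,G)$ is $\Hom(G,F\otimes K_\cX)$. This vanishes because $\mu_{\min}(G)>\mu_{\max}(F)+K_\cX\cdot H$. The stack $\cP_J(\bv)$ is open in the stack of coherent sheaves, so the second statement follows from deformation theory.
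\end{proof}

\subsection{A generic refinement}
Fix an injective homomorphism $\theta:\Lambda\to\RR$. For a class of positive rank, put
$$\tau(\bv)=\big(p_\bv,\ \theta(\bv)/r(\bv)\big),$$
and order these pairs lexicographically. Then $\tau(\bv)=\tau(\bw)$ if and only if $\bv$ and $\bw$ are proportional. A torsion-free sheaf $F$ is \emph{$\tau$-semistable} if $\tau(F')\leq\tau(F)$ for all proper nonzero subsheaves $F'$, and \emph{$\tau$-stable} if the inequalities are strict. This is King's stability \cite{King} in the finite length abelian category of semistable sheaves with a fixed reduced Hilbert polynomial. The usual arguments give the following.
\begin{itemize}
\item Every torsion-free sheaf has a unique $\tau$-Harder--Narasimhan filtration.
\item $\Hom(F,G)=0$ if $F$ and $G$ are $\tau$-semistable and $\tau(F)>\tau(G)$.
\item A nonzero map from a $\tau$-semistable sheaf to a $\tau$-stable sheaf of the same class is an isomorphism.
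\item A strictly $\tau$-semistable sheaf is an extension of two $\tau$-semistable sheaves with proportional classes.
\end{itemize}
Let $\cN(\bu)$ be the stack of $\tau$-semistable sheaves of class $\bu$. Projective spaces parameterize lines.

\begin{proposition}\label{prop-moduli}
Let $\bu$ have positive rank. There are a vector space $U$ and a smooth quasi-projective $\GL(U)$-scheme $R$ with the following properties.
\begin{enumerate}
\item $\cN(\bu)=[R/\GL(U)]$. Scalars act trivially on $R$, and with weight one on the universal sheaf $\cF_R$.
\item $R$ has a projective good quotient $N(\bu)$. The $\tau$-stable locus $R^s$ is a principal $\PGL(U)$-bundle over a smooth open subset of $N(\bu)$ of dimension $1-\chi(\bu,\bu)$.
\item An invariant open subset of $R\times\PP(U)$ containing $R^s\times\PP(U)$ is a principal $\PGL(U)$-bundle over a smooth projective scheme $T(\bu)$.
\end{enumerate}
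\end{proposition}
\begin{proof}
By \cite{Nironi}, the semistable sheaves with a fixed Hilbert polynomial are bounded, and the stack of semistable sheaves of class $\bu$ is $[R_0/\GL(U)]$. Here $R_0$ is the open subscheme of a Quot scheme parameterizing semistable $F$ with an isomorphism $U\cong\Hom(\cE,F(kH))$ for a fixed $k\gg0$. Moreover $R_0$ has a projective good quotient $M_H(\bu)$. By Lemma \ref{lem-ext2}, $R_0$ is smooth.

By boundedness, only finitely many classes $\bu'$ occur for subsheaves of sheaves in $R_0$ with the same reduced Hilbert polynomial. Since $\chi$ is nondegenerate on $\Lambda_\QQ$, we can choose $\bw\in K(\cX)$ such that $\chi(\bw,\bu)=0$, and such that $\chi(\bw,\bu')$ has the sign of $\theta(\bu')/r(\bu')-\theta(\bu)/r(\bu)$ for each of these $\bu'$. Consider the equivariant line bundle on $R_0$ with fibers $\det\mathrm R\Hom(\bw,F)$.

A one-parameter subgroup under which $F$ has a limit in $R_0$ corresponds to a weighted filtration of $F$ whose factors $G_i$ are semistable with reduced Hilbert polynomial $p_\bu$. If the weights are $k_i$, it acts on the line bundle at the limit with weight $\sum k_i\chi(\bw,G_i)$. By the Hilbert--Mumford criterion relative to $M_H(\bu)$ \cite{King,GHH}, the (semi)stable points for this line bundle, with the appropriate sign, are the $\tau$-(semi)stable sheaves. Let $R$ be the semistable locus. Its quotient is projective over $M_H(\bu)$. Since $\tau$-stable sheaves are simple, (1) and (2) follow.

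For (3), apply the same criterion, relative to $N(\bu)$, to the action of $\SL(U)$ on $R\times\PP(U)$ linearized by $\OO(1)$. A pair $(F,[s])$ is unstable if $s:\cE(-kH)\to F$ factors through a proper subsheaf $F'$ with $\tau(F')=\tau(F)$. Otherwise, for every nontrivial one-parameter subgroup under which $F$ has a limit, $s$ has a nonzero component of lowest weight. This weight is negative, so the pair is stable. (These are the stable pairs of \cite{JS}.) If an automorphism $g$ of a stable pair sends $s$ to $\lambda s$, then $s$ factors through $\ker(g-\lambda)$, and therefore $g=\lambda$. Thus $\PGL(U)$ acts freely on the semistable locus, and we let $T(\bu)$ be the quotient.
\end{proof}

Scalars act trivially on $\cF_R\boxtimes\OO_{\PP(U)}(1)$, so this sheaf descends to a family $\cF$ on $T(\bu)\times\cX$.

\subsection{Stacks of filtrations}
Let $\bu_1,\dots,\bu_\ell$ have slopes in a window $J$ and sum $\bv$. Let $\Fl(\bu_1,\dots,\bu_\ell)$ be the stack of filtrations $0=F_0\subset\cdots\subset F_\ell$ with $F_i/F_{i-1}\in\cN(\bu_i)$. By Lemma \ref{lem-ext2}, it is an iterated vector bundle stack over $\prod\cN(\bu_i)$. It is therefore smooth of dimension
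\begin{equation}\label{eq-dim}
-\sum_{i\geq j}\chi(\bu_i,\bu_j)=-\chi(\bv,\bv)+\sum_{i<j}\chi(\bu_i,\bu_j),
\end{equation}
and it is irreducible if all the $\cN(\bu_i)$ are. The map to $\cP_J(\bv)$ is representable. The same statements hold with any open substacks of the $\cP_J(\bu_i)$ in place of the $\cN(\bu_i)$.

\begin{definition}
An \emph{orthogonal decomposition} of $\bv$ in $J$ is an expression $\bv=\bu_1+\cdots+\bu_\ell$ with $\cN(\bu_i)\neq\emptyset$, $\mu(\bu_i)\in J$, $\tau(\bu_1)>\cdots>\tau(\bu_\ell)$, and $\chi(\bu_i,\bu_j)=0$ for $i<j$.
\end{definition}

The next lemma is the dimension count of \cite{DLP} and \cite[Lemma 5.2]{CH}.

\begin{lemma}\label{lem-orth}
Let $J$ be a window.
\begin{enumerate}
\item Every component of $\cP_J(\bv)$ is dominated by $\Fl(\bu_1,\dots,\bu_\ell)$ for some orthogonal decomposition of $\bv$ in $J$.
\item Given such a decomposition and $i<j$, let $F$ be $\tau$-semistable of class proportional to $\bu_i$, and let $G\in\cN(\bu_j)$. Then $\Ext^*(F,G)=0$.
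\end{enumerate}
\end{lemma}
\begin{proof}
There are countably many $\tau$-Harder--Narasimhan types, so one of them dominates a given component. For this type, \eqref{eq-dim} gives $\sum_{i<j}\chi(\bu_i,\bu_j)\geq0$. For $F$ and $G$ as in (2), we have $\Hom(F,G)=\Ext^2(F,G)=0$, so $\chi(F,G)=-\dim\Ext^1(F,G)\leq0$. Both statements follow.
\end{proof}

\section{A congruence for Chern numbers}\label{sec-cong}

Throughout this section, $M$ is a smooth connected projective variety of dimension $m$, and $R\to M$ is a principal $\PGL(U)$-bundle. A \emph{twisted bundle} is a $\GL(U)$-equivariant vector bundle on $R$ on which scalars act with weight $-1$.

Let $A\neq0$ and $B$ be twisted bundles. The projectivization of $A$ descends to a smooth projective variety $\PP(A)\to M$, and $A(1)$ and $B(1)$ descend to vector bundles on $\PP(A)$. If $\rk B-\rk A=m-1$, then $\dim\PP(A)=\rk B$, and we define the integer
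$$I(A,B)=\int_{\PP(A)}c_{\rk B}(B(1)).$$

Let $T=(R\times\PP(U))/\PGL(U)$. The bundles $A\boxtimes\OO(-1)$ and $B\boxtimes\OO(-1)$ descend to bundles $A_T$ and $B_T$ on $T$. Write $K_{\rm num}(T)$ for the numerical Grothendieck group, which is torsion-free.

\begin{lemma}\label{lem-num}
The number $I(A,B)$ depends only on $[B_T]-[A_T]\in K_{\rm num}(T)$.
\end{lemma}
\begin{proof}
We have $\PP(A)\times_MT=\PP(A_T)$, and the pushforward of $c_{\rk B}(B_T(1))$ to $T$ is $c_m(B_T-A_T)$. By flat base change, this class is numerically $I(A,B)$ times a fiber of $T\to M$. By Riemann--Roch, a class in $K_{\rm num}(T)$ determines its Chern classes up to numerical equivalence.
\end{proof}

\begin{proposition}\label{prop-cong}
Let $p$ be a prime, and let $A\neq0$ and $B$ be twisted bundles with $p(\rk B-\rk A)=m-1$. Then $p$ divides $I(A^{\oplus p},B^{\oplus p})$.
\end{proposition}
\begin{proof}
Let $\CC^*$ act on the summands of $A^{\oplus p}$ and $B^{\oplus p}$ with weights $0,1,\dots,p-1$. The fixed locus in $\PP(A^{\oplus p})$ consists of $p$ copies of $\PP(A)$. On the $j$th copy, the normal bundle is $\bigoplus_{i\neq j}A(1)$, and $B^{\oplus p}(1)$ restricts to $\bigoplus_iB(1)$. In both sums the $i$th term has weight $i-j$.

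For a vector bundle $E$, put $c(E;s)=\sum_kc_k(E)s^{\rk E-k}$. Bott's residue formula \cite{Bott} gives
$$I(A^{\oplus p},B^{\oplus p})=\sum_{j=0}^{p-1}\int_{\PP(A)}c_{\rk B}(B(1))\prod_{i\neq j}\frac{c(B(1);i-j)}{c(A(1);i-j)}.$$
The Chern classes of $A(1)$ and $B(1)$ are integral, and each $i-j$ is prime to $p$. Hence each denominator is invertible in $H^*(\PP(A),\ZZ_{(p)})$, and we can reduce each summand modulo $p$. For every $j$, the differences $i-j$ with $i\neq j$ run once through the nonzero residues. The $p$ summands are therefore congruent to one another, and their sum is divisible by $p$.
\end{proof}

\begin{remark}
The subgroup $(\ZZ/p)^2\subset\PGL_p$ given by the Heisenberg representation acts on $\PP(A^{\oplus p})$ without fixed points. The proposition is thus an instance of the principle of Conner and Floyd \cite{CF} that such actions force characteristic numbers to be divisible by $p$.
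\end{remark}

\section{Saturation}\label{sec-sat}

In this section, we apply the congruence to moduli spaces of $\tau$-stable sheaves.

\subsection{The class of a point}\label{ssec-point}
Fix $\bu$, put $m=1-\chi(\bu,\bu)$, and use the notation of Proposition \ref{prop-moduli}. Let $T$ be a connected component of $T(\bu)$, and let $q$ and $q'$ be the projections of $T\times\cX$ to $T$ and $\cX$. For $\bw\in K(\cX)$, set
$$\Phi(\bw)=-[\mathrm Rq_*\mathrm R\sHom(\cF,q'^*\bw)]\in K_{\rm num}(T).$$
For $\gamma\in K(T)$, the projection formula gives
$$\chi\big(T,\Phi(\bw)\otimes\gamma\big)=-\chi\big(\cX,\bw\otimes\mathrm Rq'_*(\cF^\vee\otimes q^*\gamma)\big),$$
where $\cF^\vee$ is the derived dual. Therefore $\Phi$ induces a homomorphism $\Lambda\to K_{\rm num}(T)$.

The same construction with $\cF_R$ produces equivariant perfect complexes of weight $-1$ on $R$. In particular, each $\Phi(\bw)$ has the form $[B_T]-[A_T]$ for equivariant bundles $A$ and $B$ of weight $-1$.

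Now let $V$ be $\tau$-stable of class $\bu$. By Lemma \ref{lem-ext2}, the complex attached to $V$ is represented by a map
\begin{equation}\label{eq-phi}
\phi:A\to B,\qquad\rk B-\rk A=m-1,
\end{equation}
of such bundles, compatibly with base change. Its kernel at a point $F$ is $\Hom(F,V)$. Thus $\phi$ fails to be injective exactly where $F\cong V$.

\begin{proposition}\label{prop-key}
Let $M$ be a connected component of $N(\bu)$ consisting of $\tau$-stable sheaves. Let $G$ be a sheaf, possibly zero, with $\Ext^*(F,G)=0$ for all $F\in M$. Suppose that
$$a\bw=b\bu+[G]$$
for some $\bw\in\Lambda$ and positive integers $a$ and $b$. Then $a$ divides $b$.
\end{proposition}
\begin{proof}
Replace $R$ by the preimage of $M$. We are then in the situation of \S\ref{sec-cong}, and the variety $T$ defined there is a component of $T(\bu)$. Choose $V\in M$, and let $\phi$ be as in \eqref{eq-phi}.

We first show that $I(A,B)=1$. The map $\phi$ gives a section of $B(1)$ on $\PP(A)$. Locally in the \'etale topology, a map from a scheme $S$ to its zero scheme consists of a family $\cF_S$ of sheaves in $M$ and a homomorphism $\cF_S\to\OO_S\boxtimes V$, defined up to a unit, which is nonzero on every fiber. Such a homomorphism is an isomorphism. Hence $S\to M$ is constant, and since $V$ is simple, so is $S\to\PP(A)$. The zero scheme is therefore one reduced point, and $I(A,B)=1$.

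Put $y=\Phi(\bu)=[B_T]-[A_T]$. Since $\Phi(G)=0$, we have $a\Phi(\bw)=by$. Let $a'$ and $b'$ be obtained by dividing $a$ and $b$ by their greatest common divisor. Then $a'\Phi(\bw)=b'y$. Choosing integers $s$ and $t$ with $sa'+tb'=1$, we find
$$y=a'\big(sy+t\Phi(\bw)\big).$$
If a prime $p$ divides $a'$, it follows that $y=p([B'_T]-[A'_T])$ for twisted bundles $A'$ and $B'$. By adding a common summand, we may assume $A'\neq0$. Lemma \ref{lem-num} and Proposition \ref{prop-cong} now give
$$1=I(A,B)=I(A'^{\oplus p},B'^{\oplus p})\equiv0\pmod p,$$
which is absurd. Hence $a'=1$.
\end{proof}

\subsection{Dividing a class}
We use Proposition \ref{prop-key} twice: first on a single ray, and then on a Harder--Narasimhan filtration.

\begin{corollary}\label{cor-ray}
Let $\be\in\Lambda$ be primitive of positive rank, and let $n\geq1$. Every connected component of $\cN(n\be)$ contains a direct sum of $n$ sheaves from $\cN(\be)$. In particular, $\cN(\be)$ is nonempty if $\cN(n\be)$ is.
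\end{corollary}
\begin{proof}
We induct on $n$. Suppose the component contains a strictly $\tau$-semistable sheaf. By degenerating the extension class, we see that it contains a sum $F'\oplus F''$ with $F'\in\cN(n'\be)$, $F''\in\cN(n''\be)$ and $n',n''<n$. We conclude by applying the inductive hypothesis to both summands.

Otherwise, the corresponding component of $N(n\be)$ consists of $\tau$-stable sheaves. Proposition \ref{prop-key} with $\bu=n\be$, $\bw=\be$, $a=n$, $b=1$ and $G=0$ shows that $n=1$.
\end{proof}

\begin{theorem}\label{thm-sat}
Let $J$ be a window, and let $\bv\in\Lambda$ have positive rank. If $\cP_J(n\bv)$ is nonempty for some $n\geq1$, then so is $\cP_J(\bv)$. If there is a semistable (respectively, $\mu$-semistable) sheaf of class $n\bv$, then there is one of class $\bv$.
\end{theorem}
\begin{proof}
Let $F\in\cP_J(n\bv)$. By Lemma \ref{lem-orth}, the component containing $F$ is dominated by the filtrations belonging to an orthogonal decomposition
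$$n\bv=n_1\be_1+\cdots+n_\ell\be_\ell,$$
where the $\be_i$ are primitive. By Corollary \ref{cor-ray}, there are sheaves $V_i\in\cN(\be_i)$. Every sheaf in $\cN(\be_i)$ is $\tau$-stable, because $\be_i$ is primitive.

Let $G=\bigoplus_{j\geq2}V_j^{\oplus n_j}$. By Lemma \ref{lem-orth}(2), $\Ext^*(V,G)=0$ for every $V\in\cN(\be_1)$. Applying Proposition \ref{prop-key} to the relation $n\bv=n_1\be_1+[G]$, we see that $n$ divides $n_1$. Then $\bv-(n_1/n)\be_1$ lies in $\Lambda$, and $n$ times this class is $n_2\be_2+\cdots+n_\ell\be_\ell$. Repeating the argument, we find that $n$ divides every $n_i$. Therefore
$$F'=\bigoplus_iV_i^{\oplus n_i/n}$$
is a point of $\cP_J(\bv)$.

The statement for $\mu$-semistability is the case $J=\{\mu(\bv)\}$. If $F$ is semistable, then so is the general sheaf in its component. In that case all the $\be_i$ have the same reduced Hilbert polynomial, and $F'$ is semistable.
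\end{proof}

Theorem \ref{thm-window}(1) follows by clearing denominators and taking direct sums in one direction, and from the Harder--Narasimhan filtration in the other.

\section{Irreducibility and the generic Harder--Narasimhan filtration}\label{sec-irr}

In this section, we show that the orthogonal decomposition in a given window is unique. We begin with a version of Mukai's argument.

\begin{lemma}\label{lem-mukai}
Let $V$ be $\tau$-stable of class $\bu$, and let $T$ be the component of $T(\bu)$ over which $V$ occurs. Then $\Phi(\bu)\in K_{\rm num}(T)$ is not the class of a vector bundle. If $\chi(\bu,\bu)\geq0$, then no positive multiple of $\Phi(\bu)$ is the class of a vector bundle.
\end{lemma}
\begin{proof}
The class $\Phi(\bu)$ has rank $m-1$, where $m=\dim\Ext^1(V,V)$. If $m=0$, the rank is negative and there is nothing to prove.

Suppose $m\geq1$. The orbit of $V$ in $R$ has codimension $m$. Hence the locus in $T$ where \eqref{eq-phi} is not injective is nonempty and has the expected codimension $m$. By the Porteous formula \cite[Theorem 14.4]{Fulton}, $c_m(\Phi(\bu))$ is represented by a nonzero effective cycle. It is numerically nonzero since $T$ is projective. On the other hand, $c_m$ vanishes on a vector bundle of rank $m-1$. Finally, if $m=1$, then every positive multiple of $\Phi(\bu)$ has rank zero and nonzero first Chern class.
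\end{proof}

\begin{proposition}\label{prop-irrN}
If $\cN(\bu)$ is nonempty, then it is irreducible. If moreover $\chi(\bu,\bu)<0$, then it contains a $\tau$-stable sheaf.
\end{proposition}
\begin{proof}
The stack is smooth, so it suffices to prove that it is connected. Write $\bu=n\be$ with $\be$ primitive. Suppose $V$ and $V'$ lie in different components of $\cN(\be)$. Then $\Hom(F,V')=\Ext^2(F,V')=0$ for every $F$ in the component of $V$. On the component of $T(\be)$ over which $V$ occurs, $\Phi(\be)=\Phi(V')$ is therefore the class of a vector bundle, contrary to Lemma \ref{lem-mukai}. Thus $\cN(\be)$ is connected, and Corollary \ref{cor-ray} shows that $\cN(n\be)$ is connected.

The strictly $\tau$-semistable sheaves lie in the images of the stacks $\Fl(n'\be,n''\be)$ with $n'+n''=n$. If $\chi(\be,\be)<0$, then \eqref{eq-dim} shows that these stacks have smaller dimension than $\cN(\bu)$.
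\end{proof}

\begin{theorem}\label{thm-irr}
A class $\bv$ has at most one orthogonal decomposition in a given window $J$. If $\cP_J(\bv)$ is nonempty, then it is irreducible.
\end{theorem}
\begin{proof}
Suppose $\sum n_i\be_i$ and $\sum n'_j\be'_j$ are distinct orthogonal decompositions of $\bv$ in $J$, with the $\be_i$ and $\be'_j$ primitive and with $r(\bv)$ as small as possible. If $\be_1=\be'_1$, we can subtract this class from both sides. By Corollary \ref{cor-ray} the results are again orthogonal decompositions, which contradicts minimality. So we may assume $\tau(\be_1)>\tau(\be'_1)$.

Put $\bu=n_1\be_1$ if $\chi(\be_1,\be_1)<0$, and $\bu=\be_1$ otherwise. In either case there is a $\tau$-stable sheaf of class $\bu$. We compute $\Phi(\bv)$ on $T(\bu)$ in two ways. By Lemma \ref{lem-orth}(2), the first decomposition gives $\Phi(\bv)=\Phi(n_1\be_1)$. The second gives a sheaf $G'=\bigoplus G'_j$ of class $\bv$ with $G'_j\in\cN(n'_j\be'_j)$. For every $F\in\cN(\bu)$, we have $\Hom(F,G')=0$ because $\tau(\be_1)>\tau(\be'_j)$, and $\Ext^2(F,G')=0$ by Lemma \ref{lem-ext2}. Hence $\Phi(n_1\be_1)=\Phi(G')$ is the class of a vector bundle. This contradicts Lemma \ref{lem-mukai}.

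By Lemma \ref{lem-orth}(1), a single stack of filtrations now dominates every component of $\cP_J(\bv)$. That stack is irreducible by Proposition \ref{prop-irrN}.
\end{proof}

\begin{corollary}\label{cor-HN}
Suppose $\cP_J(\bv)$ is nonempty. The classes of the Harder--Narasimhan factors of the general sheaf in $\cP_J(\bv)$ give the unique decomposition with the properties in Theorem \ref{thm-window}(3).
\end{corollary}
\begin{proof}
Consider the stack of filtrations with semistable factors of classes $\bv_1,\dots,\bv_\ell$, with slopes in $J$ and strictly decreasing reduced Hilbert polynomials. By the uniqueness of the Harder--Narasimhan filtration, it maps injectively to $\cP_J(\bv)$ and preserves automorphism groups. By \eqref{eq-dim}, its image has codimension $-\sum_{i<j}\chi(\bv_i,\bv_j)$, and each $\chi(\bv_i,\bv_j)$ is nonpositive as in Lemma \ref{lem-orth}. Since $\cP_J(\bv)$ is irreducible, exactly one of these disjoint images has codimension zero.
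\end{proof}

\begin{example}
It is essential to fix the window, and not merely its length. On $\PP^2$, the rigid bundles $\OO(-1)\oplus\OO(1)^{\oplus3}$ and $\OO^{\oplus3}\oplus\OO(2)$ have the same class. The slopes of each lie in a window, but no window contains both sets of slopes.
\end{example}

\section{Stable sheaves, vector bundles and applications}\label{sec-app}

In this section, we finish the proof of Theorem \ref{thm-main} and derive its consequences.

\subsection{Stable sheaves}
We adapt Schofield's argument for general subrepresentations of quivers \cite{Schofield}.

\begin{proposition}\label{prop-stable}
If there is a stable (respectively, $\mu$-stable) sheaf of class $n\bv$, then there is one of class $\bv$.
\end{proposition}
\begin{proof}
Let $J=\{\mu(\bv)\}$. By Theorems \ref{thm-sat} and \ref{thm-irr}, the general sheaf in $\cP_J(\bv)$ is semistable (respectively, $\mu$-semistable). Suppose none is stable (respectively, $\mu$-stable). Then there is a decomposition $\bv=\bv'+\bv''$ into classes of positive rank with the same reduced Hilbert polynomial (respectively, slope), such that $\cP_J(\bv)$ is dominated by the stack of sequences
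$$0\to F'\to F\to F''\to0,\qquad F'\in\cP_J(\bv'),\ F''\in\cP_J(\bv'').$$
This stack is smooth. Since all $\Ext^2$ groups among $F'$ and $F''$ vanish, the differential of its map to $\cP_J(\bv)$ has cokernel $\Ext^1(F',F'')$ (see \cite[\S2.A]{HL}). By generic smoothness, this group vanishes for some sequence.

The corresponding differential at the sum of $n$ copies of that sequence is then surjective. Hence the sheaves in a nonempty open substack of $\cP_J(n\bv)$ have a subsheaf of class $n\bv'$. As $\cP_J(n\bv)$ is irreducible and stability is open, this contradicts the hypothesis.
\end{proof}

\subsection{Vector bundles}
If $n\bv$ is the class of a vector bundle, then each $\bv|_x$ is an actual representation. The next result and Theorem \ref{thm-irr} therefore complete the proof of Theorem \ref{thm-main}.

\begin{proposition}\label{prop-lf}
Suppose that $\cX$ has finitely many stacky points, that $r(\bv)\geq2$, and that $\bv|_x$ is an actual representation for each $x$. Then the general sheaf in $\cP_J(\bv)$ is locally free.
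\end{proposition}
\begin{proof}
Let $Z\to\cP_J(\bv)$ be a smooth map from an irreducible variety. Locally on $Z\times\cX$, the family is the cokernel of a map $\psi$ of vector bundles which is injective, as a map of sheaves, over each $z\in Z$. The sheaf $F=F_z$ is locally free at $x$ if and only if $\psi(z,x)$ is injective. The kernel and cokernel of $\psi(z,x)$ are $\Tor_1(F,\CC_x)$ and $F\otimes\CC_x$, and the derivative of $\psi$ along $Z$ induces the composite
$$T_zZ\to\Ext^1(F,F)\to H^0(\sExt^1(F,F))\to\Hom\big(\Tor_1(F,\CC_x),F\otimes\CC_x\big)^{G_x}.$$
The first map is onto by smoothness. The second is onto because
$$H^2(\sHom(F,F))=\Ext^2(F^{**},F^{**})=0$$
by Lemma \ref{lem-ext2}. The third is onto because $\sExt^1(F,F)$ has finite length and $F$ has homological dimension at most one.

It follows that $\psi$ is transverse to the rank strata in the space of $G_x$-equivariant maps. At each stacky point, injective equivariant maps exist by hypothesis, so $\psi(z,x)$ is injective for general $z$. Away from the stacky points, $\psi$ fails to be injective in codimension $r(\bv)+1\geq3$, and this locus cannot dominate $Z$.
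\end{proof}

If $X$ is a surface with quotient singularities, then reflexive sheaves on $X$ are the same as vector bundles on its canonical orbifold. Theorem \ref{thm-main} thus applies to reflexive sheaves of rank at least two on every log del Pezzo surface.

\subsection{Sharp Bogomolov inequalities}
Let $\delta_H(\xi)$ be the infimum of the discriminants of $\mu$-semistable sheaves of total slope $\xi$, of any rank. It is nonnegative, by Bogomolov's inequality on a smooth finite flat cover.

\begin{corollary}\label{cor-delta}
Let $\bv\in\Lambda$ have positive rank and total slope $\xi$. There is a $\mu$-semistable sheaf of class $\bv$ if and only if either $\Delta(\bv)>\delta_H(\xi)$, or $\Delta(\bv)=\delta_H(\xi)$ and the infimum is attained.
\end{corollary}
\begin{proof}
The condition is clearly necessary. If it holds, choose a $\mu$-semistable sheaf $F$ of total slope $\xi$ with $\Delta(F)\leq\Delta(\bv)$. Then
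$$\frac{\bv}{r(\bv)}=\frac{[F]}{r(F)}-\big(\Delta(\bv)-\Delta(F)\big)[\OO_x].$$
Hence $n\bv=a[F]-b[\OO_x]$ for integers $n,a>0$ and $b\geq0$. The kernel of a surjection from $F^{\oplus a}$ to the structure sheaf of $b$ general points is $\mu$-semistable of class $n\bv$. Now apply Theorem \ref{thm-sat}.
\end{proof}

\subsection{Hilbert functions}\label{ssec-hilb}

\begin{proof}[Proof of Corollary \ref{cor-hilb}]
If $h$ is a Hilbert function, take $f$ to be the indicator function of the standard monomials of an initial ideal.

Conversely, suppose $f$ exists. We may assume that $a$ and $b$ are coprime. The conditions on $f$ form a finite system of rational linear inequalities, so we may assume that $f$ takes values in $\frac1n\ZZ$. For $1\leq k\leq n$, the monomials with $f(i,j)<k/n$ span an ideal $I_k$ of finite colength. The Hilbert functions of the $n$ quotients add up to $nh$.

Let $|h|=\sum h(d)$. Choose a prime $c$ larger than $(|h|+1)\max\{a,b\}$ and than every element of the support of $h$. Let $\cX=\PP(a,b,c)$, with $o=[0:0:1]$ the origin of the chart $[\CC^2/\mu_c]$. Let $\rho$ be the character of $\mu_c$ carried by the monomials of degree congruent to $1$. The $I_k$ define ideal sheaves cosupported at $o$, and their direct sum is $\mu$-semistable of class $n\bv$, where
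$$\bv=[\OO_\cX]-\sum_dh(d)[\OO_o\otimes\rho^d].$$
By Theorem \ref{thm-sat}, $\bv$ is the class of a torsion-free sheaf. It has rank one and degree zero, so it is the ideal sheaf of a zero-dimensional substack $Z$.

We have $\ch_2(\OO_Z)=|h|/c<1/\max\{a,b\}$. A point of $Z$ other than $o$ would contribute at least $1/\max\{a,b\}$, so $Z$ is supported at $o$. The numbers $\chi(\OO_Z(d))$ determine its character, which is therefore $\sum h(d)\rho^d$. An initial ideal of $Z$ in $\CC[x,y]$ is a monomial ideal whose quotient has the same character. Its colength is $|h|$, so its standard monomials have degree less than $c$. Hence its Hilbert function is $h$.
\end{proof}

\end{document}
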